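\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\InjRad}{InjRad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}

\title[Delocalisation from a nearly optimal spectral gap]{Delocalisation of eigenfunctions on hyperbolic surfaces with a nearly optimal spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a spectral gap close to $\frac14$ is enough, by itself, to spread the Laplacian eigenfunctions of a compact hyperbolic surface over the whole surface. Suppose that $\lambda_1\geq\frac14-\theta^2$ with $\theta$ small, and consider an eigenfunction whose eigenvalue lies in a fixed compact subset of $(\frac14,\infty)$. We show that its averaged $L^p$ norms with $1\leq p<2-16\theta$ are comparable, with constants independent of the surface, and that it is at least a constant multiple of these norms outside an arbitrarily small proportion of the surface. The corresponding statement for Ramanujan graphs is false. For Weil--Petersson random surfaces and random covers of genus $g$, it follows that with high probability every set of area proportional to $g$ carries $L^2$ mass $g^{-o(1)}$ of every such eigenfunction.
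\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Eigenfunctions of the Laplacian on a space with chaotic geodesic flow are expected to be spread out. On a fixed compact hyperbolic surface, and as the eigenvalue grows, this expectation is expressed by the Quantum Unique Ergodicity conjecture \cite{RS}. In this article we keep the eigenvalue bounded and let the genus $g$, or equivalently the area, grow. A delocalised $L^2$-normalised eigenfunction $\psi$ should then have size about $g^{-1/2}$ at most points.

The results in this direction that apply to every eigenfunction have mostly come from controlling short geodesic loops. Gilmore, Le Masson, Sahlsten and Thomas \cite{GLST} obtained $\|\psi\|_\infty\lesssim(\InjRad(X)\log g)^{-1/2}$ on Weil--Petersson random surfaces $X$, and conjectured the bound $g^{-1/2}$ up to logarithms. Adapting the work of Brooks and Lindenstrauss \cite{BL} and Ganguly and Srivastava \cite{GS} on graphs, Thomas \cite{Th} showed in the same model that a set carrying mass $\eps$ of an eigenfunction with eigenvalue $\lambda\geq\frac14$ has area at least about $g^{c\eps d(\lambda)}$. Here $c<\frac14$ and $d(\lambda)\leq\frac1{256}$, so even a set that carries essentially all of the mass is only known to have area a small power of $g$. The expected area is linear in $g$. More recently, Kim and Tao \cite{KT} used the polynomial method to prove $\|\psi\|_\infty\lesssim g^{-\alpha}$ on random covers, for some small $\alpha>0$. All of these are upper bounds on $\psi$, and they leave open the possibility that $\psi$ is negligible on all but a polynomially small proportion of the surface.

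Our hypothesis will be of a different kind: we assume only that the first non-zero eigenvalue $\lambda_1(X)$ is close to $\frac14$, the bottom of the spectrum of the hyperbolic plane. Such surfaces of large genus were first constructed by Hide and Magee \cite{HM}, and are now known to be typical \cite{AM,HMTwp,HSW,MPvH}. A spectral gap is a standard hypothesis in quantum ergodicity \cite{LS}, which describes most of the eigenfunctions.

The analogy with regular graphs suggests that a gap should say little about an individual eigenfunction. Alon, Ganguly and Srivastava \cite{AGS} constructed expanders of large girth with completely localised eigenvectors. Kamber and Kaufman \cite[Theorem 1.9]{KK} even found Ramanujan graphs on $n$ vertices, of logarithmic girth, with an eigenvector of eigenvalue $0$ supported on $O(\sqrt n)$ vertices. We show that surfaces behave differently.

\subsection{Deterministic Delocalisation}
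All compact surfaces below are connected and orientable. For a function $f$ on $X$ we write
\[
\av f=\frac1{\Vol(X)}\int_Xf,\qquad [f]_p=\left(\av|f|^p\right)^{1/p},
\]
and keep $\|f\|_p$ for the usual norm. H\"older's inequality gives $[f]_1\leq[f]_p$. For a function supported on a proportion $\kappa$ of the surface, the ratio $[f]_p/[f]_1$ is at least $\kappa^{-(1-1/p)}$. Our main result bounds this ratio for eigenfunctions.

\begin{thm}\label{thm:main}
Let $I\subset(\frac14,\infty)$ be a compact interval. There exist constants $\theta_0,C>0$ depending only on $I$, and constants $c(\delta)>0$ depending only on $I$ and $\delta$, with the following property. Suppose that $X$ is a compact hyperbolic surface with
\begin{equation}\label{eq:gap}
\lambda_1(X)\geq\tfrac14-\theta^2,\qquad 0\leq\theta\leq\theta_0,
\end{equation}
and that $\psi$ is an eigenfunction of the Laplacian on $X$ with eigenvalue in $I$.
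\begin{enumerate}
\item If $1\leq p<2$ and $p\leq2-16\theta$, then
\[
[\psi]_p\leq\exp\left(C\log^2\frac{2}{2-p}\right)[\psi]_1.
\]
\item For every $\delta\in(0,1)$,
\[
\Vol\left\{x\in X:|\psi(x)|<c(\delta)[\psi]_1\right\}\leq\delta\Vol(X).
\]
\end{enumerate}
\end{thm}

There is no assumption on the injectivity radius or on the number of short geodesics, and the constants do not involve the genus. Letting $p$ approach $2$, we can compare with the $L^2$ norm at a small cost.

\begin{thm}\label{thm:mass}
In the setting of Theorem \ref{thm:main}, let $X$ have genus $g$ and let $\|\psi\|_2=1$. Put
\[
G=\frac{10g}{\min\{1,\InjRad(X)\}},\qquad \Omega=G^{16\theta}\exp\left(C'(\log\log G)^2\right),
\]
where $C'$ is a sufficiently large constant depending only on $I$. Then
\[
\Omega^{-1}\Vol(X)^{1/2}\leq\|\psi\|_1\leq\Vol(X)^{1/2},
\]
and every measurable set $E\subseteq X$ with $\Vol(E)\geq\delta\Vol(X)$ satisfies
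\[
\|\psi\1_E\|_2^2\geq\tfrac{\delta}{2}\,c(\delta/2)^2\,\Omega^{-2}.
\]
\end{thm}

If $\lambda_1\to\frac14$ along a sequence of surfaces with $\InjRad(X)\geq g^{-O(1)}$, then $\Omega=g^{o(1)}$, and so the exponents of the genus here are optimal. A lower bound on the mass of every large set is called \emph{no-gaps delocalisation} in random matrix theory \cite{RV}. It does not follow from an upper bound on the sup norm.

Both theorems apply to each function in each eigenspace. For example, Selberg's eigenvalue conjecture predicts that compact congruence surfaces satisfy \eqref{eq:gap} with $\theta=0$. It therefore implies these bounds in the level aspect, whether or not $\psi$ is a Hecke eigenfunction.

\subsection{Random Surface Delocalisation}
We consider two models. In the first, $X$ is sampled from the moduli space of genus $g$ surfaces with the normalised Weil--Petersson volume. In the second, $X$ is a uniformly random cover of degree $n$ of a fixed compact hyperbolic surface $Y$, and its genus $g$ is comparable to $n$. An event holds \emph{with high probability} if its probability tends to one as $g\to\infty$. The following results supply everything that we need about the two models.

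\begin{thm}[{\cite{HMTwp}, \cite[Theorem 4.2]{Mi}}]\label{thm:wp}
There is $b>0$ such that, with high probability, a Weil--Petersson random surface satisfies $\lambda_1(X)\geq\frac14-g^{-b}$ and $\InjRad(X)\geq g^{-1}$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{HMTcov}}]\label{thm:cover}
There is $b>0$, depending on $Y$, such that with high probability every eigenfunction on a random degree $n$ cover of $Y$ with eigenvalue below $\frac14-n^{-b}$ is lifted from $Y$.
\end{thm}

\begin{thm}\label{thm:random}
Fix a compact interval $I\subset(\frac14,\infty)$, and numbers $1\leq p<2$ and $\delta\in(0,1)$. In either model there are constants $C,c>0$ such that, with high probability, every $L^2$-normalised eigenfunction $\psi$ with eigenvalue in $I$ satisfies
\[
[\psi]_p\leq C[\psi]_1,\qquad \|\psi\|_1\geq g^{1/2}e^{-C(\log\log g)^2},
\]
and
\[
\|\psi\1_E\|_2^2\geq c\,e^{-C(\log\log g)^2}\quad\text{for every measurable $E$ with }\Vol(E)\geq\delta\Vol(X).
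\]
\end{thm}

In particular, for any fixed $a>0$, a set carrying mass $1-g^{-a}$ must occupy all but $o(g)$ of the area. For such sets, this replaces the small power of $g$ in \cite{Th,KT} by the full area. The lower bound on $\|\psi\|_1$ is, up to the factor $g^{o(1)}$, the one that the conjectures of \cite{GLST,KT} would give.

\medskip
\noindent\textbf{Remark.} Our results concern the norms below $L^2$. They give no bound on $\|\psi\|_\infty$, and they do not improve on \cite{Th,KT} for a set that carries only a fixed fraction of the mass. We also do not treat eigenvalues tending to $\frac14$. Finally, $\theta_0$ is obtained by compactness, so the known partial results towards Selberg's conjecture cannot be inserted into Theorem \ref{thm:main}.

\section{Harmonic Analysis for Hyperbolic Surfaces}\label{sec:harmonic}
Fix the interval $I$. Eigenvalues in $I$ are written as $\lambda=\frac14+s^2$ with $s>0$, and we put $\sigma=\frac12+is$. Thus $s$ ranges over a compact subset of $(0,\infty)$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $I$ and may change between lines. We write $\langle x\rangle=(1+x^2)^{1/2}$.

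We use the unit disc as a model of the hyperbolic plane $\H$, and identify functions on $X$ with their lifts. The point $re^{i\phi}$ lies at distance $\rho$ from the origin, where $r=\tanh(\rho/2)$. Let
\[
P(z,\zeta)=\frac{1-|z|^2}{|\zeta-z|^2},\qquad|\zeta|=1,
\]
be the Poisson kernel. Integrals over the unit circle are taken against its probability measure. A reference for the background in this section is the introductory chapter of \cite{He}.

\subsection{Averaging Operators}
Let $S_\rho f(x)$ and $A_Rf(x)$ be the averages of $f$ over the circle of radius $\rho$ and over the ball of radius $R$ about $x$ in $\H$. Both operators are contractions of $L^p(X)$ for $p\geq1$.

On eigenfunctions with eigenvalue $\frac14+\nu^2$, the operator $S_\rho$ acts by the scalar $\int P(r,\zeta)^{1/2+i\nu}\df\zeta$. For $\nu=0$ this is $O((1+\rho)e^{-\rho/2})$. Since $e^{-\rho}\leq P\leq e^\rho$, it is $O((1+\rho)e^{-(1/2-\theta)\rho})$ whenever $|\operatorname{Im}\nu|\leq\theta$. Averaging over $\rho\leq R$, we see that \eqref{eq:gap} implies
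\begin{equation}\label{eq:mix}
[A_Rv-\av v]_2\leq CRe^{-(\frac12-\theta)R}[v]_2,\qquad R\geq1.
\end{equation}
This is the only way in which the spectral gap will be used.

\subsection{The Boundary Distribution}
Expanding the binomials in $P^\sigma$ gives $P(re^{i\phi},1)^\sigma=\sum_k\Phi_k(\rho)e^{ik\phi}$, where
\[
\Phi_k(\rho)=(1-r^2)^\sigma\,r^{|k|}\,\frac{\Gamma(\sigma+|k|)}{\Gamma(\sigma)\,|k|!}\;{}_2F_1\left(\sigma,\sigma+|k|;|k|+1;r^2\right).
\]
Up to a scalar, $\Phi_k$ is the only solution of the $k$th radial equation that is regular at the origin. Hence an eigenfunction with eigenvalue $\lambda$ has an expansion
\[
\psi(re^{i\phi})=\sum_{k\in\Z}c_k\Phi_k(\rho)e^{ik\phi},\qquad c_0=\psi(0).
\]
The function $\overline{\Phi_k}$ solves the same equation as $\Phi_k$. Comparing their leading terms at the origin gives $\Phi_k=m(k)\overline{\Phi_k}$, where
\begin{equation}\label{eq:m}
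m(\xi)=\frac{\Gamma(\bar\sigma)}{\Gamma(\sigma)}\,\frac{\Gamma(\sigma+|\xi|)}{\Gamma(\bar\sigma+|\xi|)}=\frac{\Gamma(\bar\sigma)}{\Gamma(\sigma)}\,|\xi|^{2is}\left(1+O(|\xi|^{-1})\right).
\end{equation}
This asymptotic is Stirling's formula. It holds in a sector about each half-axis, and so it may be differentiated. If $\psi$ is real-valued, we conclude that
\begin{equation}\label{eq:real}
\overline{c_{-k}}=m(k)\,c_k\qquad\text{for all }k\in\Z.
\end{equation}

We can centre the expansion at any point $x\in\H$, by composing $\psi$ with an orientation preserving isometry that sends $0$ to $x$. Denote the resulting coefficients by $c_k(x)$. Their moduli do not depend on the choice of isometry, so
\[
U(x)=\sum_{k\in\Z}\langle k\rangle^{-2}|c_k(x)|
\]
defines a function on $X$. It measures the size of $\psi$ near $x$.

\begin{lemma}\label{lem:U}
Let $\psi$ be an eigenfunction on $X$ with eigenvalue in $I$. Then $|c_k(x)|\leq C\langle k\rangle^{1/2}\|\psi\|_\infty$, and $[U]_p\leq C[\psi]_p$ for every $p\geq1$.
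\end{lemma}

\begin{proof}
By Gauss's connection formula, as $\rho\to\infty$,
\[
\Phi_k(\rho)=\frac{\Gamma(2is)}{\Gamma(\sigma)^2}(1-r^2)^{\bar\sigma}+m(k)\frac{\Gamma(-2is)}{\Gamma(\bar\sigma)^2}(1-r^2)^{\sigma}+o(e^{-\rho/2}).
\]
Put $F_k=(\sinh\rho)^{1/2}\Phi_k$. Then $F_k=F_k^\infty+o(1)$, where $F_k^\infty=a_+e^{is\rho}+a_-e^{-is\rho}$. As $|m(k)|=1$, the moduli $|a_\pm|$ are independent of $k$ and lie between $c$ and $C$. The radial equation reads
\[
F_k''+s^2F_k=V_kF_k,\qquad V_k=\frac{k^2-\frac14}{\sinh^2\rho},
\]
and therefore
\[
F_k(\rho)=F_k^\infty(\rho)+\int_\rho^\infty\frac{\sin(s(\rho'-\rho))}{s}V_k(\rho')F_k(\rho')\df\rho'.
\]
Let $\rho_k=\log\langle k\rangle+L$, where $L$ is a large constant. The integral of $|V_k|$ over $[\rho_k,\infty)$ is $O(e^{-2L})$, and so $|F_k-F_k^\infty|\leq Ce^{-2L}$ on this half-line. The integral of $|F_k^\infty|$ over any interval of length one is at least $c$. Fixing $L$ large enough, we obtain
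\[
\int_{\rho_k}^{\rho_k+1}|\Phi_k(\rho)|\df\rho\geq c\langle k\rangle^{-1/2}.
\]
Since $|c_k(x)\Phi_k(\rho)|\leq S_\rho|\psi|(x)$, it follows that
\[
|c_k(x)|\leq C\langle k\rangle^{1/2}\int_{\rho_k}^{\rho_k+1}S_\rho|\psi|(x)\df\rho.
\]
This gives the first claim. The second follows from Minkowski's inequality and the convergence of $\sum\langle k\rangle^{-3/2}$.
\end{proof}

By Lemma \ref{lem:U}, $f=\sum c_k\zeta^k$ is a distribution on the circle, and $\psi(z)=\int P(z,\zeta)^\sigma f(\zeta)\df\zeta$. The kernel $P^\sigma$ oscillates. To have a positive kernel, we pass to the ordinary harmonic extension of the same distribution,
\begin{equation}\label{eq:h}
h(z)=\int P(z,\zeta)f(\zeta)\df\zeta=\sum_{k\in\Z}c_kr^{|k|}e^{ik\phi},\qquad z=re^{i\phi}.
\end{equation}
This function is complex-valued, depends on the choice of origin, and satisfies $h(0)=\psi(0)$.

\begin{lemma}\label{lem:h}
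For all $z$ in the disc, $|h(z)|\leq Ce^{d(0,z)/2}U(z)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an orientation preserving isometry with $\gamma(0)=z$ and $\gamma^{-1}(0)=r=|z|$. Recall that $P(\gamma w,\gamma\zeta)|\gamma'(\zeta)|=P(w,\zeta)$, and in particular $|\gamma'(\zeta)|=P(r,\zeta)$. A change of variables shows that the boundary distribution of $\psi\circ\gamma$ is $\tilde f=|\gamma'|^{1-\sigma}f\circ\gamma$. Its Fourier coefficients are therefore the $c_k(z)$. The same change of variables gives
\[
h(z)=\int f(\gamma\zeta)\df\zeta=(1-r^2)^{\sigma-1}\int|\zeta-r|^{1-2is}\tilde f(\zeta)\df\zeta.
\]
The prefactor has modulus $\cosh(d(0,z)/2)$. It remains to show that the Fourier coefficients of $\beta(\phi)=|e^{i\phi}-r|^{1-2is}$ are $O(\langle k\rangle^{-2})$, uniformly in $r$. For $|\phi|\leq\pi$ and $j=1,2,3$ we have
\[
|\beta^{(j)}(\phi)|\leq C|e^{i\phi}-r|^{1-j}\leq C|\phi|^{1-j}.
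\]
Split $\beta'$ with a smooth cutoff at $|\phi|\approx1/|k|$. Bound the inner part trivially, and integrate the outer part by parts twice. This shows that the $k$th coefficient of $\beta'$ is $O(1/|k|)$, as required.
\end{proof}

\section{A Sub-Mean Value Inequality with Exponent Below One}

\subsection{Outline of the proof}
The mean value property bounds $|\psi(x)|$ by about $e^{R/2}$ times an average of $|\psi|$ at distance $R$ from $x$. By \eqref{eq:mix}, an optimal spectral gap makes such an average contract by about $e^{-R/2}$ in $L^2$. These two rates cancel, and on a graph the example of \cite{KK} shows that nothing more can be said. On a surface, we show that the first rate improves when $|\psi|$ is replaced by $|\psi|^q$ with $q$ slightly less than one.

\begin{thm}\label{thm:submean}
There exist $q_0\in[\frac34,1)$ and $C,R_0>0$, depending only on $I$, with the following property. If $\psi$ is a real-valued eigenfunction with eigenvalue in $I$ on a compact hyperbolic surface $X$, then
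\[
|\psi(x)|^q\leq C\exp\left(\left(\frac12-\frac{1-q}{4}\right)R\right)A_R(U^q)(x)
\]
for all $x\in X$, $q\in[q_0,1)$ and $R\geq R_0$.
\end{thm}

By Lemma \ref{lem:h}, it is enough to show that the mean of $|h|^q$ over circles decays only slowly as the circles grow. For $q=1$ the mean increases. For $q<1$ it can decrease, because $|h|$ may concentrate. We argue as follows.
\begin{enumerate}
\item A boundary function of constant argument that satisfies the limiting form of \eqref{eq:real} has lacunary spectrum. Positivity then prevents it from concentrating. [Lemma \ref{lem:lacunary}]
\item By compactness, $|h|$ does not concentrate at places where the triangle inequality in the Poisson formula is nearly an equality. [Lemma \ref{lem:stable}]
\item The loss caused by concentration is of order $1-q$. [Lemma \ref{lem:loss}]
\item At the remaining places the triangle inequality gives a gain that does not vanish as $q\to1$, and this outweighs the loss. [Lemma \ref{lem:step}]
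\end{enumerate}

The principle that a Fourier constraint can push subharmonicity below the exponent one goes back to Stein and Weiss \cite{SW}, and was developed by Janson \cite{Ja} and Uchiyama \cite{Uc}. Our scheme of playing $L^1$ monotonicity against the rigidity of its equality case is modelled on the work of Ayoush, Stolyarov and Wojciechowski \cite{ASW,St} on the dimension of measures with restricted spectrum. The Riesz product in Lemma \ref{lem:lacunary} is the classical device of Sidon.

\subsection{The Equality Case}

\begin{lemma}\label{lem:lacunary}
Let $u\geq0$ be a continuous function on $\R$ with $\int u(x)\langle x\rangle^{-2}\df x\leq1$. Suppose that for some $\omega$ of modulus one,
\[
(|\xi|^{2is}-\omega)\,\widehat u=0\quad\text{on }\R\setminus\{0\}.
\]
Then $u\leq C_0$ on $[-1,1]$, where $C_0$ depends only on $I$.
\end{lemma}

\begin{proof}
Put $\Lambda=e^{\pi/s}$ and $\kappa=1-\Lambda^{-1}$. The zeros of $|\xi|^{2is}-\omega$ are simple and have the form $\pm\xi_j$, with $\xi_j=\xi_0\Lambda^j$ for $j\in\Z$. We index them so that $4/\kappa\leq\xi_0<4\Lambda/\kappa$. Then $\widehat u$ is supported in $\Sigma=\{0\}\cup\{\pm\xi_j:j\in\Z\}$. Near $\pm\xi_j$ it agrees with the Fourier transform of $b_j\cos(\xi_jx+\alpha_j)$, for some $b_j\geq0$ and $\alpha_j\in\R$.

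Choose an integer $n\leq C$ with $(\Lambda^n-1)^{-1}\leq\kappa/2$. Let $J$ be a finite set of non-negative integers lying in one residue class modulo $n$, and consider
\[
\mathcal R(x)=\prod_{j\in J}\left(1-\cos(\xi_jx+\alpha_j)\right)\geq0.
\]
Expanding the product gives $1-\sum_{j\in J}\cos(\xi_jx+\alpha_j)$, together with exponentials of frequency $\pm\xi_j+\nu$. Here $\nu$ is a non-empty signed sum of distinct $\xi_l$ with $l\in J$ and $l<j$. The choice of $n$ gives
\[
2\leq\xi_0/2\leq|\nu|\leq\kappa\xi_j/2.
\]
The distance from $\pm\xi_j$ to the rest of $\Sigma$ is $\kappa\xi_j\geq4$. Thus each frequency $\pm\xi_j+\nu$ lies at distance at least $2$ from $\Sigma$.

Fix a Schwartz function $\chi\geq0$ with $\int\chi=1$ and with $\widehat\chi$ supported in $[-1,1]$. By the above,
\[
0\leq\int u\chi\mathcal R=\int u\chi-\frac12\sum_{j\in J}b_j.
\]
Summing over the residue classes, we obtain $\sum_{j\geq0}b_j\leq2n\int u\chi\leq C$.

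The remainder $u_0=u-\sum_{j\geq0}b_j\cos(\xi_jx+\alpha_j)$ has its spectrum in $|\xi|\leq(1-\kappa)\xi_0$. Hence $u_0=u*\chi_1$, where $\widehat{\chi_1}$ is a smooth function equal to one for $|\xi|\leq(1-\kappa/2)\xi_0$ and to zero for $|\xi|\geq\xi_0$. We may take $|\chi_1(x)|\leq C\langle x\rangle^{-2}$, and then $|u_0|\leq C$ on $[-1,1]$.
\end{proof}

For the rest of this section, $h\not\equiv0$ is a harmonic function of the form \eqref{eq:h} whose coefficients satisfy \eqref{eq:real}. Given $t\geq0$, we magnify the scale $e^{-t}$ near the boundary by setting
\[
H(x,y)=h\left(\exp\left(ie^{-t}(x+iy)\right)\right)=\sum_kc_k\,e^{-|k|e^{-t}y}\,e^{ike^{-t}x},\qquad y>0.
\]
This is harmonic in the upper half-plane and periodic in $x$. For functions of the real variable $x$, the symbol $\av$ will denote the average over a period. If $P_y(x)=y/(\pi(x^2+y^2))$, then $H(\cdot,y+y')=P_y*H(\cdot,y')$.

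Given $y_0\in(0,\frac12]$, define
\[
N=P_{1-y_0}*|H(\cdot,y_0)|,\qquad N'=P_1*|H(\cdot,y_0/2)|,\qquad M(x)=\sup_{|x'-x|\leq1}|H(x',y_0)|.
\]
The kernel $P_{1-y_0}$ is comparable to $\langle x\rangle^{-2}$, with absolute constants. We have $N>0$, and the triangle inequality gives $|H(x,1)|\leq N(x)$. The ratio $M/N$ measures concentration at height $y_0$, while $N'$ serves only to provide compactness. In the next lemma it is essential that $C_1$ does not depend on $y_0$.

\begin{lemma}\label{lem:stable}
There is a constant $C_1\geq1$, depending only on $I$, with the following property. For every $y_0\in(0,\frac12]$ and $K\geq1$, there exist $\eta\in(0,1)$ and $t_0\geq1$, depending only on $I$, $y_0$ and $K$, such that if $t\geq t_0$ and
\[
N'(x)\leq KN(x),\qquad|H(x,1)|\geq(1-\eta)N(x),
\]
then $M(x)\leq C_1N(x)$.
\end{lemma}

\begin{proof}
Let $C_1=2\pi C_0+1$, and suppose that the claim fails for some $y_0$ and $K$. We then have counterexamples $H_n$ with $\eta_n\to0$, $t_n\to\infty$ and $s_n\to s$. Condition \eqref{eq:real} is preserved by rotations of the disc and by multiplication by positive numbers. We may therefore assume that $x=0$ and $N(0)=1$ for each $n$.

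The bound $N'(0)\leq K$ and the Poisson formula show that the $H_n$ are locally uniformly bounded in $y>y_0/2$. After passing to a subsequence, the functions $F_n=H_n(\cdot,y_0)$ converge locally uniformly to a function $F$. Since $\int P_{1-y_0}|F_n|=1$, they also converge as tempered distributions. Write $H_n(0,1)=e^{i\alpha_n}|H_n(0,1)|$, where we may assume that $\alpha_n\to\alpha$. Then
\[
\int P_{1-y_0}\left(|F_n|-\re(e^{-i\alpha_n}F_n)\right)=1-|H_n(0,1)|\leq\eta_n.
\]
The integrand is non-negative, so $F=e^{i\alpha}u$ with $u\geq0$. By Fatou's lemma, $\int u\langle x\rangle^{-2}\df x\leq2\pi$.

Let $m_n$ be the multiplier \eqref{eq:m} for the parameter $s_n$. By \eqref{eq:real}, the Fourier transform of $\overline{F_n}$ equals $m_n(e^{t_n}\xi)\widehat{F_n}$ away from the origin. Along a further subsequence, $m_n(e^{t_n}\xi)$ converges smoothly on compact subsets of $\R\setminus\{0\}$ to $\omega'|\xi|^{2is}$, where $|\omega'|=1$. In the limit,
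\[
e^{-i\alpha}\widehat u=\omega'|\xi|^{2is}e^{i\alpha}\widehat u\quad\text{on }\R\setminus\{0\}.
\]
Lemma \ref{lem:lacunary} now gives $u\leq2\pi C_0$ on $[-1,1]$. Thus $M(0)\leq C_1$ for large $n$, which is a contradiction.
\end{proof}

\subsection{Propagation Towards the Boundary}
We first quantify the loss due to concentration.

\begin{lemma}\label{lem:loss}
There is an absolute constant $C$ such that, for $q\in[\frac34,1)$ and $y_0\in(0,\frac12]$,
\[
\av|H(\cdot,y_0)|^q\geq\av N^q-C(1-q)\av\left(N^q\left(1+\log^+\frac MN\right)\right).
\]
\end{lemma}

\begin{proof}
Put $F=|H(\cdot,y_0)|$. For $v\geq0$ and $w>0$, the inequality $e^{-x}\geq1-x$ gives
\[
v^q\geq w^{q-1}v\left(1-(1-q)\log^+(v/w)\right).
\]
Apply this with $v=F(x')$ and $w=N(x)$. Multiply by $P_{1-y_0}(x-x')$, integrate over $x'\in\R$, and average over $x$. The result is $\av F^q\geq\av N^q-(1-q)\mathcal E$, where
\[
\mathcal E=\av_x\int P_{1-y_0}(x-x')\,N(x)^{q-1}F(x')\log^+\frac{F(x')}{N(x)}\df x'.
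\]
From the form of the kernel, $N(x')\leq C\langle x-x'\rangle^2N(x)$. As $2(1-q)\leq\frac12$, this gives
\[
N(x)^{q-1}\leq C\langle x-x'\rangle^{1/2}N(x')^{q-1},\qquad\log^+\frac{F(x')}{N(x)}\leq\log^+\frac{F(x')}{N(x')}+C+2\log\langle x-x'\rangle.
\]
The function $\langle x\rangle^{-3/2}(1+\log\langle x\rangle)$ is integrable, and so
\[
\mathcal E\leq C\av\left(N^{q-1}F\left(1+\log^+\frac FN\right)\right).
\]
This last average is unchanged if we first average the integrand over $[x-1,x+1]$. On that interval $N$ is comparable to $N(x)$ and $F\leq M(x)$, while the integral of $F$ is at most $CN(x)$. The lemma follows.
\end{proof}

For $q\in[\frac34,1)$, let
\[
a(t)=\frac1{2\pi}\int_0^{2\pi}\left|h\left(\exp(-e^{-t}+i\phi)\right)\right|^q\df\phi.
\]
When $H$ is the magnification at scale $e^{-t}$, we have $\av|H(\cdot,y)|^q=a(t-\log y)$.

We shall use the following inequality of Hardy and Littlewood \cite[\S9, Lemma 2]{FS}. If $H$ is harmonic on a Euclidean disc $D$ with centre $z$, then
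\begin{equation}\label{eq:HL}
|H(z)|^q\leq\frac C{|D|}\int_D|H|^q.
\end{equation}
The constant can be taken uniform for $q\in[\frac34,1]$, by the case $q=\frac34$ and H\"older's inequality.

\begin{lemma}\label{lem:step}
There exist $T,t_0\geq1$ and $q_0\in[\frac34,1)$, depending only on $I$, such that for all $q\in[q_0,1)$ and $t\geq t_0$ there is $t'\in[t+T,t+T+2]$ with
\[
a(t')\geq e^{-(1-q)T/4}a(t).
\]
\end{lemma}

\begin{proof}
Let $T\geq1$, to be chosen below, and put $y_0=e^{-T}$. We write $C_T$ for constants, at least one, that may depend on $T$ as well as $I$. We may assume that $a(t')\leq a(t)$ for all $t'\in[t+T,t+T+2]$, since otherwise there is nothing to prove.

Let $M'(x)=\sup_{|x'-x|\leq1}|H(x',y_0/2)|$. Apply \eqref{eq:HL} on discs of radius $y_0/4$. These lie in the strip $e^{-2}y_0\leq y\leq y_0$, so our assumption gives $\av M'^q\leq C_Ta(t)$. Next, $N'(x)\leq C\sum_{n\in\Z}\langle n\rangle^{-2}M'(x+n)$. Since $\frac34\leq q<1$, this implies $N'(x)^q\leq C\sum_n\langle n\rangle^{-3/2}M'(x+n)^q$. Finally, $H(\cdot,y_0)=P_{y_0/2}*H(\cdot,y_0/2)$. Altogether,
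\begin{equation}\label{eq:moderate}
\av N'^q\leq C_Ta(t),\qquad M\leq C_TN'.
\end{equation}

Define the gain in the triangle inequality by
\[
\mathcal G=\av\left(N^q-|H(\cdot,1)|^q\right)=\av N^q-a(t),
\]
and note that the integrand is non-negative. We bound $\av(N^q\log^+(M/N))$ by splitting a period into three sets.

On the set where $N'>KN$, the second bound in \eqref{eq:moderate} gives
\[
N^q\log^+\frac MN\leq N'^q\sup_{v>K}v^{-3/4}\log(C_Tv).
\]
By the first bound in \eqref{eq:moderate}, we can fix $K=K(T)$ so large that this set contributes at most $a(t)$. Let $\eta$ and $t_0$ be given by Lemma \ref{lem:stable} for this $K$ and $y_0$.

On the set where $N'\leq KN$ and $|H(\cdot,1)|\geq(1-\eta)N$, Lemma \ref{lem:stable} gives $M\leq C_1N$. This set contributes at most $(a(t)+\mathcal G)\log C_1$.

On the remaining set we have $M/N\leq C_TK$ and $|H(\cdot,1)|<(1-\eta)N$. The latter implies $N^q\leq2\eta^{-1}(N^q-|H(\cdot,1)|^q)$, so this set contributes at most $C_T\mathcal G$.

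Inserting the three estimates into Lemma \ref{lem:loss} yields
\[
a(t+T)\geq a(t)+\mathcal G-(1-q)\left(C_2a(t)+C_T\mathcal G\right),
\]
where $C_2\geq1$ does not depend on $T$. Now take $T=8C_2$. Then choose $q_0\geq\frac34$ so close to one that $(1-q_0)C_T\leq1$ and $(1-q_0)C_2\leq\frac12$. For $q\geq q_0$ we obtain
\[
a(t+T)\geq\left(1-(1-q)C_2\right)a(t)\geq e^{-2(1-q)C_2}a(t)=e^{-(1-q)T/4}a(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:submean}]
Place $x$ at the origin and let $h$ be as in \eqref{eq:h}. We may assume that $h(0)=\psi(x)\neq0$. Applying \eqref{eq:HL} to $H$ on discs of radius $\frac12$ centred at height one, we find for $t\geq1$ that
\begin{equation}\label{eq:thicken}
a(t)\leq C\int_{t-1}^{t+1}a,\qquad\sup_{\R}|H(\cdot,1)|^q\leq Ce^t\int_{t-1}^{t+1}a.
\end{equation}
By the maximum principle, the supremum here is at least $|h(0)|^q$. Taking $t=t_0+1$, we find $t_1\in[t_0,t_0+2]$ with $a(t_1)\geq c|\psi(x)|^q$. Repeated use of Lemma \ref{lem:step} produces $t_1<t_2<\cdots$, with successive differences in $[T,T+2]$, such that
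\[
a(t_j)\geq c\,e^{-(1-q)t_j/4}|\psi(x)|^q.
\]

If $R\geq R_0$ with $R_0$ large, then some $t_j$ lies in $[R-T-4,R-2]$. The circle defining $a(t)$ has hyperbolic radius $\rho(t)=\log\coth(e^{-t}/2)$. For $t\geq0$ we have $t\leq\rho(t)\leq t+1$, and $\rho'(t)$ is comparable to one. The circles with $|t-t_j|\leq1$ therefore lie in the ball of radius $R$, and have length comparable to its area. By \eqref{eq:thicken} and Lemma \ref{lem:h},
\[
a(t_j)\leq Ce^{qR/2}\int_{t_j-1}^{t_j+1}S_{\rho(t)}(U^q)(x)\df t\leq Ce^{qR/2}A_R(U^q)(x).
\]
Comparing the two bounds on $a(t_j)$ completes the proof, because $\frac q2+\frac{1-q}4=\frac12-\frac{1-q}4$. None of the constants depends on $q$.
\end{proof}

\section{Delocalisation of Eigenfunctions from the Spectral Gap}
Let $q_0$ be as in Theorem \ref{thm:submean}, and set $\eps_0=1-q_0\leq\frac14$ and $\theta_0=\eps_0/8$. We assume that $X$ satisfies \eqref{eq:gap}. The \emph{density} of a measurable set $S\subseteq X$ is $\mu(S)=\Vol(S)/\Vol(X)$.

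It is enough to prove Theorem \ref{thm:main} for real-valued $\psi$. Indeed, part (1) then follows for complex $\psi$ from the triangle inequality. For part (2), we use whichever of the real and imaginary parts has the larger $L^1$ norm.

\subsection{Proof of Theorem \ref{thm:main}}
The first step shows that the large values of $\psi$ carry little of its $L^{2q}$ norm.

\begin{lemma}\label{lem:tail}
Suppose that $0<\eps\leq\eps_0$ and $\theta\leq\eps/8$. Then for $1\leq p\leq2-2\eps$,
\[
[\psi]_{2-2\eps}\leq\tfrac43\,\tau^{2-2\eps-p}\,[\psi]_p,\qquad\text{where }\tau=\exp\left(C\eps^{-1}\log\eps^{-1}\right).
\]
\end{lemma}

\begin{proof}
Put $q=1-\eps$ and normalise $\psi$ so that $[\psi]_{2q}=1$. By Lemma \ref{lem:U}, the function $v=U^q$ satisfies $\av v\leq[v]_2\leq C$. Let $\tau=e^R$ with $R\geq R_0$, and let $S=\{|\psi|>\tau\}$. Then $\mu(S)\leq\tau^{-2q}$. Theorem \ref{thm:submean} and \eqref{eq:mix} give
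\begin{align*}
\left[\1_S|\psi|^q\right]_2&\leq Ce^{(\frac12-\frac\eps4)R}\left(\mu(S)^{1/2}\av v+[A_Rv-\av v]_2\right)\\
&\leq Ce^{(\frac12-q)R}+CRe^{(\theta-\frac\eps4)R}\\
&\leq Ce^{-R/4}+CRe^{-\eps R/8}.
\end{align*}
This is at most $\frac12$ when $R$ is a sufficiently large multiple of $\eps^{-1}\log\eps^{-1}$. For this choice,
\[
\tfrac34\leq\av\left(\1_{X\setminus S}|\psi|^{2q}\right)\leq\tau^{2q-p}[\psi]_p^p\leq\tau^{2q-p}[\psi]_p,
\]
where the last step uses $[\psi]_p\leq[\psi]_{2q}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Lemma \ref{lem:tail} with $\eps=\eps_0$ and $p=1$ gives
\begin{equation}\label{eq:base}
[\psi]_{2-2\eps_0}\leq C[\psi]_1.
\end{equation}
Now let $0<\eps\leq\eps_0$ with $\eps\geq8\theta$. The same lemma with $p=2-4\eps$ gives
\[
[\psi]_{2-2\eps}\leq\eps^{-C}[\psi]_{2-4\eps}.
\]
We apply this to $\eps,2\eps,4\eps,\dots$ for as long as these numbers are at most $\eps_0$, and finish with \eqref{eq:base}. There are $O(\log\eps^{-1})$ steps, so
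\[
[\psi]_{2-2\eps}\leq\exp\left(C\log^2\eps^{-1}\right)[\psi]_1.
\]
Taking $\eps=\min\{\eps_0,1-p/2\}$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Normalise $\psi$ so that $[\psi]_1=1$. By \eqref{eq:base} and H\"older's inequality, the set $\{|\psi|\geq\frac12\}$ has density at least $2b$, where $b>0$ depends only on $I$. By \eqref{eq:mix}, we can choose $R$, depending only on $I$ and $\delta$, so that
\begin{equation}\label{eq:mix2}
[A_Rv-\av v]_2\leq\tfrac12\delta\sqrt b\,[v]_2\qquad\text{for all }v\in L^2(X).
\end{equation}
Since $\av A_{R+1}|\psi|=1$, Markov's inequality shows that
\[
S=\left\{x\in X:|\psi(x)|\geq\tfrac12\text{ and }A_{R+1}|\psi|(x)\leq b^{-1}\right\}
\]
has density at least $b$.

Consider all solutions $u$ of $\Delta u=\lambda u$, with $\lambda\in I$, on the ball $B(0,R+1)\subset\H$, such that $|u(0)|\geq\frac12$ and the mean of $|u|$ is at most $b^{-1}$. By elliptic regularity, every sequence of these has a subsequence converging locally uniformly to a non-zero solution. Such a limit is real-analytic, so its zero set has measure zero. Hence there is $c(\delta)>0$ such that, for every $u$ in this family, the set $\{|u|<c(\delta)\}$ fills at most a proportion $\delta/2$ of $B(0,R)$.

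Let $Z=\{x\in X:|\psi(x)|<c(\delta)\}$. We have just shown that $A_R\1_Z\leq\delta/2$ on $S$. Together with \eqref{eq:mix2}, this gives
\[
\frac\delta2\,\mu(S)\geq\av\left(\1_S\,A_R\1_Z\right)\geq\mu(S)\mu(Z)-\frac12\delta\sqrt{b\,\mu(S)}.
\]
Dividing by $\mu(S)\geq b$, we conclude that $\mu(Z)\leq\delta$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:mass} and \ref{thm:random}}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Put $\iota=\min\{1,\InjRad(X)\}$. By elliptic regularity, $|\psi(x)|^2$ is at most a constant times the integral of $|\psi|^2$ over the unit ball about $x$ in $\H$. Distinct lifts of a point of $X$ are at distance at least $2\iota$, so this ball contains $O(\iota^{-2})$ of them. It follows that $\|\psi\|_\infty\leq C\iota^{-1}\leq CG[\psi]_2$. For $1\leq p<2$, the inequality $[\psi]_2^2\leq\|\psi\|_\infty^{2-p}[\psi]_p^p$ then gives
\[
[\psi]_2\leq(CG)^{2-p}[\psi]_p.
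\]
Choose $p$ so that $2-p=\max\{16\theta,1/\log G\}$. Theorem \ref{thm:main}(1) now shows that $[\psi]_2\leq\Omega[\psi]_1$, provided that $C'$ is large. Since $[\psi]_2=\Vol(X)^{-1/2}$, this is the lower bound on $\|\psi\|_1$. The upper bound is the Cauchy--Schwarz inequality.

If $\mu(E)\geq\delta$, then by Theorem \ref{thm:main}(2) the set $E$ has a subset of density at least $\delta/2$ on which
\[
|\psi|\geq c(\delta/2)[\psi]_1\geq c(\delta/2)\,\Omega^{-1}\Vol(X)^{-1/2}.
\]
Squaring and integrating over this subset completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
In the Weil--Petersson model, Theorem \ref{thm:wp} allows us to take $\theta=g^{-b/2}$ and $G\leq10g^2$. Then $G^{16\theta}$ is bounded, and the result follows from Theorems \ref{thm:main} and \ref{thm:mass}.

For random covers, we have $\InjRad(X)\geq\InjRad(Y)$, and we take $\theta=n^{-b/2}$ with $b$ as in Theorem \ref{thm:cover}. The surface $X$ need not satisfy \eqref{eq:gap}, because it inherits any small eigenvalues of $Y$. Let $\Pi$ be the spectral projection of $X$ onto the eigenvalues below $\frac14-\theta^2$. With high probability its range is spanned by lifts of finitely many fixed eigenfunctions of $Y$. In that case $\|\Pi v\|_\infty\leq C_Y[v]_1$, and we may write $A_Rv=A_R\Pi v+A_R(1-\Pi)v$ with
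\[
\|A_R\Pi v\|_\infty\leq C_Y[v]_1,\qquad[A_R(1-\Pi)v]_2\leq CRe^{-(\frac12-\theta)R}[v]_2.
\]
This decomposition replaces \eqref{eq:mix} in the proof of Lemma \ref{lem:tail}. The only other use of \eqref{eq:mix} was to obtain \eqref{eq:mix2}. That inequality still holds for a suitable $R$, since $\lambda_1(X)\geq\min\{\lambda_1(Y),\frac14-\theta^2\}$. The conclusions of Theorems \ref{thm:main} and \ref{thm:mass} therefore hold for $X$, with constants that also depend on $Y$, and the result follows as before.
\end{proof}

\end{document}
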